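# A Gross–Zagier formula for unbalanced twists of automorphic representations of unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi$ be a conjugate self-dual cuspidal representation of $\mathrm{GL}_N$ of minimal weight over a CM field of degree $2d$. Its self-dual twists $\Pi\otimes\chi$ fall into $(N+1)^d$ regions according to the infinity-type of $\chi$. The arithmetic inner product formula of Li–Liu concerns even $N$ and the single balanced region. We construct cycles for the other regions, in even and odd rank, on products of a unitary Shimura variety with CM abelian varieties, and we compute their heights in terms of $L'(1/2,\Pi\otimes\chi)$. Under explicit local hypotheses, it follows that a simple central zero produces a non-zero homologically trivial cycle, as predicted by Beilinson and Bloch.

## 1. Introduction

Let $g$ be a newform of weight two, and let $\chi$ be an anticyclotomic character of an imaginary quadratic field, of infinity-type $(\ell,-\ell)$. When $L(g,\chi,s)$ has sign $-1$, one expects its central derivative to be the height of an algebraic cycle. For $\ell=0$ the cycle is a Heegner point [GZ]. For $\ell\neq0$ one uses instead the diagonal cycle attached to $g$ and two CM forms (see [GK], and [CD] for the resulting Euler system).

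This article treats the corresponding problem in higher rank. Let $F/F^+$ be a CM extension with quadratic character $\eta$, and put $d=[F^+:\mathbb Q]$. Let $\Pi$ be a conjugate self-dual cuspidal representation of $\mathrm{GL}_N(\mathbb A_F)$ of *minimal weight*, that is, with the infinitesimal character of the trivial representation. Let $\chi$ be a Hecke character with
$$\chi|_{\mathbb A_{F^+}^\times}=\eta^N,\qquad \chi_\tau(z)=(z/|z|)^{m_\tau}\quad(\tau\mid\infty).$$
The positions of the $m_\tau$ among $N-1,N-3,\dots,1-N$ divide these characters into $(N+1)^d$ regions. Each region contains exactly one infinity-type with all $|m_\tau|\le N$.

For even $N$, the balanced region $m=0$ carries the cycles of Kudla and of Graham–Shah [GS]. The heights of Kudla's cycles were computed by Li–Liu [LL1, LL2] (see also [Chi, Rau]), and Liu [Liu4] has formulated a version for general balanced weights. Graham [Gr] constructs $p$-adic $L$-functions in the regions adjacent to the balanced one. He raises the question of what happens in the remaining regions, such as the corners of his Figure 1, where the sign is $-1$.

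We give cycles and a height formula for these regions. There are two main differences from the balanced case:

- The relevant unitary group is usually not quasi-split, so there is no generating series from which to extract a cycle.
- Our cycles may exist only at deep level at the bad primes, where no regular model is available.

### 1.1. Statement of the main results

**Assumption 1.1.1.** Throughout, $d\ge2$ and $N\ge4$, and every place of $F^+$ above a prime factor of $2\operatorname{disc}(F^+)$ splits in $F$.

Let $W=W_1\oplus\dots\oplus W_N$ be an orthogonal sum of skew-Hermitian lines over $F$ which are pairwise isomorphic at every inert place, and put $H=\mathrm U(W)$. If $F/F^+$ ramifies at some finite place, all signatures occur. Choose conjugate-symplectic characters $\mu_i$ such that, in the Weil representation attached to $(W_i,\mu_i)$ and a positive definite space, the compact unitary group fixes the Gaussian. Put $\mu=\prod\mu_i$, and fix a splitting character $\xi$ for $H$ with $\xi|_{\mathbb A_{F^+}^\times}=\eta^N$.

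Let $\sigma$ be a cuspidal representation of $H(\mathbb A)$ with cuspidal base change. We assume that each $\sigma_\tau$ is the discrete series generated by the Gaussian for a positive definite space of rank $N$. Put
$$\Pi=\mathrm{BC}(\sigma)\otimes\xi^{-1}\mu,\qquad L(s,\sigma)=L(s,\Pi\otimes\mu^{-1}),$$
omitting archimedean factors, and assume that the sign is $-1$.

By theta dichotomy [GI], there is a unique totally positive definite Hermitian space $\mathbb V$ of rank $N$ over $\mathbb A_F$ to which every $\sigma_v$ lifts, and $\mathbb V$ is incoherent. Let $G=\mathrm U(\mathbb V)$, let $\pi=\theta(\sigma)$, and let $\omega=\omega_1\otimes\dots\otimes\omega_N$ be the Weil representation of $G(\mathbb A_f)\times H(\mathbb A_f)$. Let $X=(X_K)$ be the associated tower of projective Shimura varieties over $F$, of dimension $N-1$.

Each $\varphi\in\omega_i$ defines a complex linear combination $a_i(\varphi)$ of morphisms from $X$ to a CM abelian variety $A_i$ (§2.2). Let $B_i=A_i^\vee$ and $B=\prod B_i$, and let $\mathcal P_i$ be the Poincaré bundle. Our cycles are
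$$z(\varphi_1\otimes\dots\otimes\varphi_N)=\prod_{i=1}^N(a_i(\varphi_i)\times1)^*c_1(\mathcal P_i)\in\mathrm{CH}^N(X\times B)_{\mathbb C}.$$
The canonical metrics on the $\mathcal P_i$ give arithmetic classes $\hat z(f)$ for $f\in\omega$. Fix canonically metrised symmetric ample bundles $\hat\Theta_i$ on $B_i$, and set
$$\mathrm{ht}(f,f')=\operatorname{vol}(K)\,\widehat{\deg}\Big(\hat z(f)\cdot\overline{\hat z(f')}\cdot\prod_i\hat\Theta_i^{\dim B_i-1}\Big).$$

Chow groups are not known to be finite-dimensional, so we isolate $\sigma$ as follows. Let $S$ be a finite set of primes outside which all the data are unramified, and let $\mathbb T^S$ be the spherical Hecke algebra of $G$ at the split places outside $S$. Call a linear form on $\mathbb T^S$ *discrete* if it equals $\sum c_\lambda\lambda$, where $\lambda$ runs over characters of unitary representations and $\sum|c_\lambda|<\infty$. The $c_\lambda$ are unique, by the Stone–Weierstrass theorem. The *$\sigma$-coefficient* of the form is $c_{\lambda_\sigma}$, where $\lambda_\sigma$ is the character of $\pi$.

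The analytic side involves the doubling integral
$$Z(f,f')=\sum_\phi\phi(1)\int^\natural_{H(\mathbb A)}(hf,f')\,\overline{\phi(h)}\,dh .$$
Here $\phi$ runs over an orthonormal basis of the cusp forms in the packet of $\sigma$, and we use Gaussians at infinity. The symbol $\natural$ means that the integral at each finite $v$ is multiplied by $b_v(0)/L(1/2,\sigma_v)$, where $b(s)=\prod_{j=1}^NL(2s+j,\eta^j)$.

Finally, let $w$ be a finite place of $F$. For a non-zero isotropic $y\in\mathbb V_w$, view $y\otimes W_w$ as a subgroup of the Heisenberg group. Let $\omega[w]\subset\omega$ be the space of vectors which vanish in the coinvariants of all these subgroups. For $w$ split, the local component of $\omega$ has a model $\mathcal S(M_N(F_w))$ in which $\omega[w]$ consists of the functions supported on $\mathrm{GL}_N(F_w)$.

**Theorem A.** *Let $w_1,w_2$ be split places of distinct residue characteristics, and let $f,f'\in\omega[w_1]\cap\omega[w_2]$. Then the form $\mathsf t\mapsto\mathrm{ht}(\mathsf tf,f')$ on $\mathbb T^S$ is discrete, and its $\sigma$-coefficient is*
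$$C\cdot L'(1/2,\sigma)\cdot Z(f,f').$$
*The constant $C\ne0$ depends only on $\mathbb V$, the $(W_i,\mu_i)$ and the normalisations.*

There is no restriction on the ramification of $\sigma$ or of the $\mu_i$. The condition at $w_1,w_2$ can always be achieved by a Hecke operator which does not kill $\pi$, namely the inverse of the central Euler factor.

**Theorem B.** *Suppose that $L'(1/2,\sigma)\neq0$. Suppose also that, at every finite non-split $v$, the characters $\mu_v|\cdot|^{\pm1/2}$ do not occur in the supercuspidal support of $\pi_v$. Then there is $f\in\omega^K$, for some $K$, such that $z(f)$ is homologically trivial and has non-zero image in the localisation of $\mathrm{CH}^N(X_K\times B)_{\mathbb C}$ at $\ker\lambda_\sigma\subset\mathbb T^S$, for all sufficiently large $S$.*

**Corollary C.** *Suppose that $F/F^+$ ramifies at some finite place. Let $\Pi$ be conjugate self-dual and cuspidal of minimal weight, and let $\chi$ be as above with all $|m_\tau|\le N$. Assume that:*

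1. *at no finite non-split $v$ does the parameter of $\Pi_v\otimes\chi_v$ contain a summand $\mathbf 1\boxtimes\mathrm{Sym}^{2k-1}$;*
2. *if $N$ is even and $\sum m_\tau/2$ is odd, then $\Pi_u$ descends to the non-quasi-split unitary group at some ramified place $u$.*

*If $L(s,\Pi\otimes\chi)$ has a simple zero at $s=1/2$, then the conclusion of Theorem B holds for a datum $(W,\mu_i,\sigma)$ with this $\Pi$ and with $\mu=\chi^{-1}$.*

**Remark 1.1.2.** For $N=2n$, $d=2$ and $m_\tau=\pm2$, these are the corner regions of [Gr] in minimal weight, and condition (2) is vacuous. We do not treat higher weights, and we prove nothing about $p$-adic Abel–Jacobi images. As in [LL1], we use the endoscopic classification for unitary groups.

**Remark 1.1.3.** The cycles $z(f)$ are relatives of Liu's Fourier–Jacobi cycles [Liu2]. The link between the Albanese variety and a CM value of Kudla's generating series is due to Liu (the "doubling formula for CM data" of *op. cit.*). He conjectured a related formula in odd rank in [Liu3]. The use of a unimodular overlattice follows Borcherds and [HM], and the treatment of almost self-dual level in [LZ].

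### 1.2. Method of proof

Integration along $B$ expresses the height as a product of $N$ adelic line bundles on $X$. We show that each of them equals the value at a CM point of a generating series of *arithmetic* special divisors. The height is therefore a CM value of the derivative of a Siegel Eisenstein series on $\mathrm U(N,N)$, by the arithmetic Siegel–Weil formula in the style of [Ku]. The stabiliser of this CM point is $H\times H$, so the doubling method applies.

At a bad prime we embed $X$ in a Shimura variety of unimodular level. The resulting error terms are theta functions for coherent spaces. Their $\sigma$-coefficients vanish because $L(1/2,\sigma)=0$.

### 1.3. Structure of the article

In §2 we construct the line bundles and identify them over $F$. In §3 we study the reduction of the maps $a_i$. The height is computed in §4, and the Eisenstein series is analysed in §5. The main results are proved in §6.

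### 1.4. Notation and conventions

- Picard groups, Chow groups and groups of morphisms have complex coefficients. A bar conjugates the coefficients.
- We enlarge the base field freely, always normalising arithmetic degrees relative to $F$.
- $\psi$ is the standard additive character. For a coherent space $V$, we write $\theta_V(\varphi)$ for the theta function on $\mathrm U(V)(\mathbb A)$.
- For a non-split place $v$ of $F^+$, $V(v)$ is the coherent space which differs from $\mathbb V$ only at $v$. For real $v$ it has signature $(N-1,1)$ there.
- The set $S$ contains $2$ and the residue characteristics of $w_1,w_2$. Outside $S$, the vectors $f,f'$ are products of the spherical vectors of the $\omega_i$.

## 2. Theta functions and line bundles

### 2.1. Automorphic preliminaries

We use the following known facts.

**(A1)** A discrete automorphic representation of a unitary group has a base change, which is determined by its Satake parameters at almost all split places. Those with base change $\mathrm{BC}(\sigma)$, or $\Pi$, are exactly the members of the corresponding global $L$-packets. They are tempered and occur with multiplicity one [Mok, KMSW, Ram, Ca].

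**(A2)** Let $\sigma_v$ be tempered. Its doubling integrals converge near $s=0$. For finite $v$, the integral $\int(hf,f')\overline{(h\phi,\phi')}\,dh$ is not identically zero exactly when $\theta(\sigma_v)\ne0$. In that case it factors, in both $f$ and $f'$, through the irreducible quotient $\sigma_v\otimes\theta(\sigma_v)$ of $\omega_v$. Moreover, $\theta(\sigma_v)$ determines $\sigma_v$. See [GI, GQT, Ya].

**Lemma 2.1.1.** *For $V=V(v)$, no theta function for the pair $(\mathrm U(V),H)$ has a non-zero $\lambda_\sigma$-component on $\mathrm U(V)$.*

*Proof.* The group $\mathrm U(V)$ is anisotropic. By (A1), an automorphic representation $\pi'$ with character $\lambda_\sigma$ is tempered with base change $\Pi$. Its lifts to the smaller groups in the Witt tower of $W$ vanish, since otherwise its Satake parameters would not be unitary. By the Rallis inner product formula [GQT, Ya], the norm of its lift to $H$ is a multiple of $L(1/2,\Pi\otimes\mu^{-1})=0$. ∎

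### 2.2. Maps to CM abelian varieties

The rest of this section applies to any totally positive definite incoherent space of rank at least $4$.

For $\tau\colon F\to\mathbb C$, the variety $X_\tau$ is uniformised by $V(\tau)$. Replacing the Gaussian at $\tau$ by the standard cocycle of degree one in the Fock model gives a harmonic one-form $\theta_i^\tau(\varphi)$ for each $\varphi\in\omega_i$ [BMM].

By [Liu2, Theorem 1.1 and §4], $H^1(X_\tau,\mathbb C)$ is a multiplicity-free sum of theta lifts of characters of $\mathrm U(1)$. Moreover, there is an abelian variety $A_i/F$ with CM by a field $M_i\subset\mathbb C$ with the following property. Pulling back an eigenclass $\epsilon_i^\tau\in H^1(A_{i,\tau},\mathbb C)$ embeds $\mathrm{Hom}(\mathrm{Alb}\,X,A_i)\otimes_{M_i}\mathbb C$ in $H^1(X_\tau,\mathbb C)$, and the image contains all the $\theta^\tau_i(\varphi)$.

The group $G(\mathbb A_f)$ acts on locally constant morphisms through the determinant, so Hecke eigenvalues separate these from $H^1$. Fix $\tau_0$. There is then a unique equivariant map
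$$a_i\colon\omega_i\to\mathrm{Mor}(X,A_i)\otimes_{M_i}\mathbb C,\qquad a_i(\varphi)^*\epsilon_i^{\tau_0}=\theta_i^{\tau_0}(\varphi).$$
Let $U$ be a totally positive definite space over $F$, and mark with $\sharp$ the objects attached to $\mathbb V\oplus U$. Theta forms factor on restriction to $X\to X^\sharp$, so uniqueness gives
$$a_i^\sharp(\varphi\otimes\varphi^U)|_X=\theta_U(\varphi^U)(1)\,a_i(\varphi).\tag{2.2.1}$$

We write $\alpha(\otimes\varphi_i)=\prod a_i(\varphi_i)^*\epsilon_i\in H^N(X)$, and use the same notation in $\ell$-adic cohomology. The cohomology class of $z(f)$ is the tensor product of $\alpha(f)$ with a fixed non-zero class on $B$.

### 2.3. The line bundles

Let $\hat{\mathcal L}_i(\varphi,\varphi')$ be the Deligne pairing, along $X\times B_i\to X$, of $a_i(\varphi)^*\hat{\mathcal P}_i$, of $\overline{a_i(\varphi')^*\hat{\mathcal P}_i}$, and of $\dim B_i-1$ copies of $\hat\Theta_i$ (see [YZ]). It is a non-zero multiple of the pullback of $\hat{\mathcal P}_i$ along $(a_i(\varphi),\overline{a_i(\varphi')})$, where $A_i$ and $B_i$ are identified up to isogeny by $\Theta_i$. Hence, up to non-zero constants:

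- its curvature, and its cohomology class, is $a_i(\varphi)^*\epsilon_i\wedge\overline{a_i(\varphi')^*\epsilon_i}$;
- it comes from a line bundle on any model to which both maps extend;
- its degree on a curve is a definite Hermitian form in the restrictions of the two maps modulo constant maps.

Let $e_i$ be a basis of $W_i$, and let $\rho$ be the Heisenberg action. The formula $\Phi(x)=(\rho(x\otimes e_i)\varphi,\varphi')$ identifies $\omega_i\otimes\bar\omega_i$ with $\mathcal S(\mathbb V_f)$, and we write $\hat{\mathcal L}_i(\Phi)$ accordingly. At infinity, the Gaussians correspond to $q_i^{(x,x)}$, where $q_i^t=e^{-2\pi\operatorname{tr}(y_it)}$ for some totally positive $y_i\in F^+\otimes\mathbb R$. For pure tensors $f,f'$, the projection formula gives
$$\mathrm{ht}(f,f')=c\,\operatorname{vol}(K)\,\hat{\mathcal L}_1(\Phi_1)\cdots\hat{\mathcal L}_N(\Phi_N),\qquad c\neq0.\tag{2.3.1}$$

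### 2.4. Comparison with special divisors

Let $Z_t(\Phi)$ be Kudla's special divisors, where $Z_0(\Phi)$ is $\Phi(0)$ times the dual of the Hodge line bundle. Let $\theta^\tau_{\rm KM}(\Phi)$ be the Kudla–Millson theta form at the point $\sqrt{-1}\,y_i$. Its cohomology class is $\sum_t[Z_t(\Phi)]q_i^t$ by [KM].

In the Fock model, the Kudla–Millson cocycle is the product of the degree one cocycle and its conjugate [BMM]. So $\theta^\tau_{\rm KM}(\varphi\otimes\bar\varphi')$ is a constant multiple of $\theta_i^\tau(\varphi)\wedge\overline{\theta_i^\tau(\varphi')}$. We rescale $\hat{\mathcal L}_i$ so that its curvature at $\tau_0$ is $\theta^{\tau_0}_{\rm KM}$.

**Proposition 2.4.1.** *We have $\mathcal L_i(\Phi)=\sum_tZ_t(\Phi)q_i^t$ in $\mathrm{Pic}(X)$. For every $\tau$, the curvature of $\hat{\mathcal L}_i(\Phi)$ is $\theta^\tau_{\rm KM}(\Phi)$.*

*Proof.* The first identity holds in cohomology, as one sees at $\tau_0$. Let $n$ be the rank. At an unramified split place, every Satake parameter occurring in $\mathcal S(\mathbb V_v)$ has an entry of absolute value $q_v^{(n-3)/2}$. The parameters occurring in $\mathrm{Pic}^0(X)$ have absolute values $1$ and $q_v^{(n-2)/2-j}$ with $j\in\mathbb Z$. As $n\geq4$, the span of all the $\mathcal L_i(\Phi)$ and $Z_t(\Phi)$ meets $\mathrm{Pic}^0(X)$ trivially. This proves the first claim.

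By multiplicity one, $a_i(\varphi)^*\epsilon_i^\tau=\sum_\beta c_\beta\,\theta_i^\tau(\varphi)_\beta$, where $\beta$ runs over central characters. By the first claim, $\mathcal L_i(\Phi)$ has class $[\theta_{\rm KM}^\tau(\Phi)]$. The cup product of the $\beta$-part with the conjugate of the $\beta'$-part is non-zero, because two non-zero degree one classes on a compact congruence ball quotient of dimension at least two have Hecke translates with non-zero product [Ve]. So $c_\beta\bar c_{\beta'}$ is independent of $\beta,\beta'$, and the identity of classes is an identity of forms. ∎

## 3. Integral models

### 3.1. Unimodular extensions

Fix a place $\nu$ of $\bar F$ above $w$, $v$ and $p$. Since the $W_i$ are isomorphic at inert places, we may choose the $e_i$ to have norms of equal valuation at each place above $p$. After rescaling the forms on $\mathbb V$ and $W$ by inverse totally positive factors, a Hermitian lattice $M$ at $p$ is unimodular exactly when $M\otimes e_i$ is self-dual for $\psi$. These choices only rename the objects of §2.

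A *unimodular extension* is a totally positive definite space $U$ together with a unimodular lattice $\Lambda^\sharp\subset\mathbb V_p\oplus U_p$. Put $\Lambda=\Lambda^\sharp\cap\mathbb V_p$ and $\Lambda_U=\Lambda^\sharp\cap U_p$. Then $\Lambda^\sharp$ identifies $\Lambda^\vee/\Lambda$ with $\Lambda_U^\vee/\Lambda_U$. Every integral $\Lambda$ arises in this way: take $U_p=-\mathbb V_p$ and glue diagonally. If $\Lambda$ is unimodular, one can take $U=0$.

Let $K_p^\sharp$ be the stabiliser of $\Lambda^\sharp$. Its intersection $K_p$ with $G$ is the group which preserves $\Lambda$ and acts trivially on $\Lambda^\vee/\Lambda$.

Let $\varphi_i^0$ be a unit vector fixed by $\Lambda^\sharp\otimes e_i$. It is an eigenvector for $K_p^\sharp$, and $\varphi_i^0\otimes\bar\varphi_i^0=1_{\Lambda^\sharp}$. For $p=2$ this function carries a sign $\psi_2(b(x,x))$, for a constant $b$. The sign only multiplies divisors of norm $t$ by $\psi_2(bt)$, and we suppress it.

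**Lemma 3.1.1.** *Suppose that $\varphi_p$ is fixed by $\Lambda\otimes e_i$. Then there is a prime-to-$p$ vector $\varphi^U$ such that, for all $\varphi^p$,*
$$a_i(\varphi_p\otimes\varphi^p)=a_i^\sharp(\varphi_i^0\otimes\varphi^p\otimes\varphi^U)|_X.$$

*Proof.* The linear forms $\theta_U(-\otimes\varphi^U)(1)$ separate vectors at $p$, by weak approximation in the Heisenberg group. So by (2.2.1), every contraction of $\varphi_i^0$ against a linear form in the $U$-variable has the required property. These contractions form a non-zero subspace of the $\Lambda$-fixed vectors. It is stable under the finite Heisenberg group of $\Lambda^\vee/\Lambda$, which acts irreducibly on those vectors. ∎

### 3.2. Extension of the maps

Let $\mathcal X^\sharp$ be the model of $X^\sharp$ at $\nu$ of level $K_p^\sharp$ constructed in [RSZ] (see also [LZ, HLSY]). It parametrises abelian schemes $A$ with extra structure, relative to a fixed CM abelian scheme $A_0$. A *special homomorphism* is an element of $\mathrm{Hom}_{\mathcal O_F}(A_0,A)\otimes\mathbb Z_{(p)}$. A point is *supersingular* if $A$ is $F$-linearly isogenous to a power of $A_0$. There are no such points when $v$ splits.

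The model is smooth unless $v$ ramifies. In the ramified case it has normal fibres, and finitely many singular points, all supersingular. Each is étale locally the quotient of a quadric $\sum x_j^2=c$ by $\pm1$ [Pa]. Blowing up these points gives the Krämer model.

We write $\mathcal Z^\sharp_t(\Psi)$ for the Kudla–Rapoport divisors [KR] weighted by a prime-to-$p$ function $\Psi$, and $\mathcal Z(x)$ for their local analogues. In the ramified case they are $\mathbb Q$-Cartier. The pullback of $\mathcal Z(x)$ is then the Krämer divisor minus one half of each exceptional divisor on which $x$ is defined (the local calculation behind [BHKRY, Theorem C]).

Let $\mathcal X^1$ be the normalisation of $\mathcal X^\sharp$ in the cover on which the characters of $K_p^\sharp$ on the $\varphi_i^0$ become trivial.

**Lemma 3.2.1.** *After enlarging the base field, all the maps $a_i^\sharp(\varphi^0_i\otimes\varphi^p)$ extend to $\mathcal X^1$. Moreover*
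$$\mathcal L_i^\sharp(1_{\Lambda^\sharp}\otimes\Psi)=\sum_t\mathcal Z^\sharp_t(\Psi)q_i^t\quad\text{in }\mathrm{Pic}(\mathcal X^\sharp).\tag{3.2.2}$$

*Proof.* The part of the cover coming from the determinant is geometrically trivial. On elements of determinant one, the characters are trivial if $p=2$, because the special linear groups concerned are perfect. If $p$ is odd, they compare two splittings of the metaplectic double cover, and so are quadratic. By Abhyankar's lemma and purity, the cover becomes étale over the smooth locus after enlarging the base. The maps extend over this locus by Weil's theorem.

Near a singular point, pull back to the quadric. The cover splits there, by purity for complete intersections. Successive blow-ups resolve the quadric with rationally chain connected fibres. The maps extend to the resolution and contract these fibres, so they descend by normality.

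Finally, the connected components of the special fibre are integral. So (3.2.2) follows from Proposition 2.4.1. ∎

### 3.3. The non-supersingular locus

Let $\Omega$ be a complete algebraically closed valued field extending $(\bar F,\nu)$, with residue field $\kappa$. The next lemma is a form of the Hodge–Newton filtration.

**Lemma 3.3.1.** *Let $\zeta$ be an $\Omega$-point of $X^\sharp$ at infinite level, with non-supersingular reduction $\bar\zeta$.*

1. *There is a non-zero totally isotropic subspace $Y\subset\mathbb V^\sharp_w$ such that $\zeta n$ and $\zeta$ have the same reduction in $\mathcal X^1$ for all $n$ in the unipotent radical $N_Y$ of its stabiliser. If $\zeta\in X$, then $Y\subset\mathbb V_w$, and $Y$ does not depend on $U$.*
2. *The point $\bar\zeta$ has a lift to characteristic zero to which all its special homomorphisms extend.*

For split $v$, we label the two factors of $\mathbb V_v$ so that (1) holds.

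*Proof.* The $p$-divisible groups of $A_0$ and $A$ give a Hermitian $F_v$-bundle $\mathcal E=\mathcal Hom(\mathcal E_{A_0},\mathcal E_A)$ on the Fargues–Fontaine curve [SW]. It is obtained from $\mathbb V_v^\sharp\otimes\mathcal O$ by enlarging by length one at one point, and shrinking dually at the conjugate point.

Its part $\mathcal E^{>0}$ of positive slope is non-zero and isotropic. The sheaf $\mathcal E^{>0}\cap(\mathbb V_v^\sharp\otimes\mathcal O)$ has degree at least $0$, so it equals $Y\otimes\mathcal O$ for a subspace $Y$, and the enlargement takes place inside $\mathcal E^{>0}$. If $\zeta\in X$, then $U_v\otimes\mathcal O$ is an unmodified direct summand, so $Y\subset\mathbb V_w$.

It follows that $N_Y$ preserves $\mathcal E$ and acts trivially on its slope graded pieces. Thus $N_Y$ lies in the identity component of the group of self-quasi-isogenies. This connected group acts on the Rapoport–Zink tower and fixes reductions [CS, §4.2]. The orbit of $\zeta$ is connected, so it has a single reduction in the finite cover $\mathcal X^1$. This proves (1).

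For (2), split $\Lambda^\sharp_v$ as $(\Lambda_v^\sharp\cap Y)\oplus\Lambda_0\oplus\Lambda'$, with $\Lambda'$ isotropic and $\Lambda_0$ orthogonal to the other two summands. The Hodge–Tate filtration respects this splitting. By [SW],
$$A[v^\infty]=\mathcal G\times(A_0[v^\infty]\otimes\Lambda_0)\times\mathcal G^\vee.$$
For reasons of slope, the special homomorphisms at $\bar\zeta$ land in the middle factor. There they are given by elements of $\Lambda_0$. At the other places above $p$, the whole $p$-divisible group has the form of this middle factor. So the Serre–Tate lift of $\bar\zeta$, taken factor by factor, has the required property. ∎

For $\zeta\in X$, let $r_{i,\zeta}\colon\omega_i\to A_i(\kappa)\otimes\mathbb C$ send $\varphi$ to the reduction of $a_i(\varphi)(\zeta)$.

**Proposition 3.3.2.** *If $\zeta$ has non-supersingular reduction, then $\bigotimes_ir_{i,\zeta}$ vanishes on $\omega[w]$.*

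*Proof.* By Lemmas 3.1.1, 3.2.1 and 3.3.1, each $r_{i,\zeta}$ is $N_Y$-invariant. Fix $0\neq y\in Y$. It suffices to show that $r_{i,\zeta}$ is invariant under $\rho(y\otimes W_{i,w})$.

Suppose $v$ is non-split, and use the mixed model attached to $y$. The transvections along $y$ act by the characters $\psi(b\langle x,x\rangle)$ of the variable $x\in W_{i,v}$. Since $W_{i,v}$ is anisotropic, $r_{i,\zeta}$ factors through evaluation at $x=0$. This gives the invariance.

Suppose $v$ splits. Apply the $N_Y$-invariance to $\mathbb V\oplus U_1$, where $U_1$ is a line, and use (2.2.1). It shows that $r_{i,\zeta}\otimes\mathrm{id}$ is invariant under $(x,u)\mapsto(x+uy,u)$ in the model $\mathcal S(\mathbb V_w\oplus F_w)$. Evaluating at each $u$ gives invariance under translation by $F_wy$. ∎

### 3.4. The supersingular locus

Choose a basis $u$ of $\Lambda_U$ lying in $U$. Let $\mathcal Z\to\mathcal X^\sharp$ be the Kudla–Rapoport cycle attached to the Gram matrix and the prime-to-$p$ orbit of $u$. By Witt's theorem for unimodular lattices, $X_{K_pK^p}$ is the open and closed part of its generic fibre on which $u$ is primitive at $p$.

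Let $v$ be non-split. By Rapoport–Zink uniformisation, the preimage in $\mathcal X^1$ of the supersingular locus of $\mathcal Z$ is covered by maps $j_g\colon D\to\mathcal X^1$. Here $D$ runs over a finite set of projective varieties, and $j_g$ is the translate of $j_1$ by $g\in G(\mathbb A_f^p)$.

**Lemma 3.4.1.** *Fix $D$ and $\varphi^U$. There are finitely many vectors $\varphi'_k$ at $p$ for the space $V(v)$, and elements $b_k\in\mathrm{Mor}(D,\bar A_i)$, such that for all $\varphi^p$ and $g$,*
$$j_g^*a_i^\sharp(\varphi_i^0\otimes\varphi^p\otimes\varphi^U)=\sum_k\theta_{V(v)}(\varphi'_k\otimes\varphi^p)(g)\,b_k$$
*modulo constant maps.*

*Proof.* By equivariance we may take $g=1$. Choose a curve $\Gamma\to D$ such that a morphism from $D$ to an abelian variety is constant as soon as it is constant on $\Gamma$. For $x\in(V(v)\oplus U)_p$, put $\Phi'(x)=\deg\mathcal Z(x)|_\Gamma$.

This is a Schwartz function. Indeed, it has compact support, and $\mathcal Z(x)\cap\Gamma$ depends only on $x$ modulo the lattice of homomorphisms defined on all of $\Gamma$. If $\Gamma\subset\mathcal Z(x)$, then $\mathcal O(\mathcal Z(x))$ restricts on $\Gamma$ to the dual Hodge bundle, which is also the value used for $x=0$.

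Write $\Phi'=\sum\varphi'_k\otimes\bar\varphi_k''$, and let $\varphi$ be any prime-to-$p$ vector for $\mathbb V^\sharp$. By (3.2.2),
$$\deg\mathcal L^\sharp_i(\varphi_i^0\otimes\varphi,\varphi_i^0\otimes\varphi)|_\Gamma=\sum_k\theta(\varphi'_k\otimes\varphi)(1)\,\overline{\theta(\varphi''_k\otimes\varphi)(1)}.$$
The left side is definite. So $j_1^*a_i^\sharp(\varphi_i^0\otimes\varphi)$ is constant whenever all the $\theta(\varphi_k'\otimes\varphi)(1)$ vanish, and hence is a linear function of these numbers. It remains to write theta functions for $V(v)\oplus U$ as sums of products. ∎

Fix $f_p$, and choose lifts as in Lemma 3.1.1. Taking cup products gives finitely many vectors $f'_k$ at $p$ and classes $\alpha_k\in H^N(D)$ with
$$j_g^*\alpha(f_p\otimes f^p)=\sum_k\theta_{V(v)}(f_k'\otimes f^p)(g)\,\alpha_k.\tag{3.4.2}$$

## 4. Computation of the height

### 4.1. Arithmetic special divisors

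Let $v_1,v_2$ be the places of $F^+$ below $w_1,w_2$. In this section we consider only functions $\Phi\in\mathcal S(\mathbb V_f)$ whose components at $v_1$ and $v_2$ vanish at $0$. For each $p$, choose a unimodular extension such that $\Phi_p$ is a function on $\Lambda^\vee/\Lambda$. We take $\Lambda_v$ unimodular whenever $\Phi_v$ is the characteristic function of a unimodular lattice, and we use a single $U$ for almost all $p$.

A special homomorphism on $\mathcal Z$ is a sum $x+a$, with $x\perp U$ and $a\in U\cap\Lambda_U^\vee$. Fix $a$. Let $\mathcal Z(t,a)$ be the locus of those with $(x,x)=t$, weighted by $\Phi^p(x)$. It depends only on $a$ modulo $\Lambda_U$. Put
$$\mathcal Z_t(\Phi)=\sum_{a\in\Lambda^\vee/\Lambda}\Phi_p(a)\,\mathcal Z(t,a).$$
Its restriction to the closure of $X$ is a $\mathbb Q$-Cartier extension of $Z_t(\Phi)$.

Equip these divisors with Kudla's Green functions [Ku, Liu1], with parameter $y_i$. This defines arithmetic divisors $\hat Z_t(\Phi)$, for all $t\in F^+$, on one projective model of $X_K$.

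Call an arithmetic class *constant* if it is pulled back from the base on each connected component. Modulo constants, a class on a fixed model is determined by its generic fibre, its curvature, and its degrees on curves in the special fibres. We say that a series *converges modulo constants* if these three data converge absolutely.

**Lemma 4.1.1.** *The series $\sum_t\hat Z_t(\Phi)q_i^t$ converges to $\hat{\mathcal L}_i(\Phi)$ modulo constants. At each $\nu$, the series $\sum_t\mathcal Z_t(\Phi)q_i^t$ converges numerically on all of $\mathcal Z$ to the restriction of $\mathcal L_i^\sharp(1_{\Lambda^\sharp}\otimes\Phi^p\otimes\Phi^U)$, for any $\Phi^U$ such that*
$$\sum_{u'\in U\cap(a+\Lambda_U)}\Phi^U(u')q_i^{(u',u')}=\Phi_p(a)\quad\text{for all }a.$$

*Proof.* The generic fibre and the curvature are given by Proposition 2.4.1. A function $\Phi^U$ as in the statement exists, because the sums displayed are linearly independent functionals of $\Phi^U$. By (2.2.1), the corresponding bundle restricts to $\hat{\mathcal L}_i(\Phi)$ on $X$. Pull (3.2.2) back to $\mathcal Z$ and group the terms according to $a$. This gives the claim, provided that $\deg\mathcal Z(t,a)|_\Gamma$ grows polynomially in $t$ for every curve $\Gamma$.

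To check this, we may assume $\Phi^p\ge0$. The homomorphisms defined on all of $\Gamma$ lie in a positive definite lattice, so their contribution is polynomially bounded. The same holds for the exceptional divisors. All other homomorphisms contribute non-negatively. Their contribution is thus bounded in terms of $\deg\mathcal Z^\sharp_{t+(a,a)}(\Phi^p\otimes\Psi)|_\Gamma$, for any $\Psi\ge0$ with $\Psi(a)=1$. This last degree is a Fourier coefficient of a modular form. ∎

### 4.2. The constant

**Proposition 4.2.1.** *Fix a totally positive line $U_1$. There are $\Phi^1\in\mathcal S(U_{1,f})$ with $\vartheta=\sum_{u'\in U_1}\Phi^1(u')q_i^{(u',u')}\neq0$, and a choice of unimodular extensions, such that*
$$\vartheta\,\hat{\mathcal L}_i(\Phi)=\sum_t\Big(\sum_{u'\in U_1}\Phi^1(u')\,\hat Z_{t-(u',u')}(\Phi)\Big)q_i^t .$$
*The outer sum converges absolutely in all intersection numbers. The function $\Phi^1$ depends only on $\Phi_{v_1},\Phi_{v_2}$, and the extension at $p$ depends only on $\Phi_p$ and $\Phi^1$.*

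*Proof.* Put $\mathbb V^+=\mathbb V\oplus U_1$. For $v=v_1,v_2$, the group $\mathrm{GL}_{N+1}(\mathcal O_v)$ acts trivially on the $\mathrm{SL}_{N+1}(F^+_v)$-coinvariants of $\mathcal S(\mathbb V_v^+\setminus0)$. This is because every small ball is fixed by a subgroup whose determinant is all of $\mathcal O_v^\times$.

Choose $\Phi^1_v$ to transform under $\mathcal O_v^\times$ by a sufficiently ramified character. Then $\Phi_v\otimes\Phi_v^1$ has no component invariant under the central $\mathcal O_v^\times$, so it vanishes in the coinvariants. Choose the other components of $\Phi^1$ so that $\vartheta\ne0$. Now $\Phi\otimes\Phi^1$ is a finite sum of functions $(g_1-1)(g_2-1)\Psi$, with $g_j\in\mathrm{SL}_{N+1}(F^+_{v_j})$ and $\Psi$ as in §4.1. Apply §4.1 to $X^+$, using small lattices of the form $\Lambda\oplus\Lambda_1$.

The construction at $p$ commutes with the action of the prime-to-$p$ group. So
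$$\delta_{j,t}=\hat Z_t^+(g_j\Psi)-g_j\hat Z_t^+(\Psi)$$
is supported above the residue characteristic of $v_j$, and
$$\hat Z^+_t\big((g_1-1)(g_2-1)\Psi\big)=(g_1-1)(g_2-1)\hat Z^+_t(\Psi)+(g_2-1)\delta_{1,t}+(g_1-1)\delta_{2,t}.$$
By Lemma 4.1.1, $\sum\delta_{j,t}q_i^t$ converges to $0$ modulo constants. The $g_j$ act trivially on connected components, so $g_j-1$ kills constants. It therefore turns convergence modulo constants into convergence of intersection numbers. Hence
$$\hat{\mathcal L}_i^+(\Phi\otimes\Phi^1)=\sum_t\hat Z_t^+(\Phi\otimes\Phi^1)q_i^t$$
exactly.

Now restrict to $X$. An extension $(U,\Lambda^\sharp)$ for $X^+$ gives the extension $(U_1\oplus U,\Lambda^\sharp)$ for $X$. With this choice, the divisor and the Green function of $x+u'$ restrict to those of $x$. The left side restricts to $\vartheta\hat{\mathcal L}_i(\Phi)$ by (2.2.1). ∎

### 4.3. Local intersection numbers

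Let $v$ be finite and non-split. Let $I_v(s)$ be the degenerate principal series of $\mathrm U(W\oplus W^-)$, normalised so that Siegel–Weil sections in rank $N$ lie in $I_v(0)$. Write $W_T(s,\cdot)$ for its Whittaker integrals, and $\gamma_v$ for the Weil index of $\mathbb V_v^N$.

For a Schwartz function $\Psi$, let $O(T,\Psi)$ be the density at $T$ of the image of $\Psi(x)\,dx$ under the Gram map. We choose the measure on $G_v$ so that $O(T,\Psi)$ is the orbital integral of $\Psi$.

Let $x\in V(v)_v^N$ have non-singular Gram matrix $T$, and let $a\in(\Lambda_v^\vee/\Lambda_v)^N$. Put
$$\mathrm{Int}(x,a)=\sum_{M\supset\Lambda_{U,v}}\text{möb}(M/\Lambda_{U,v})\,\mathrm{Int}(M;x+a).$$
Here $M$ runs over lattices in $U_v$, and möb is the Möbius function. The number $\mathrm{Int}(M;x+a)$ is the intersection number, on the Rapoport–Zink space, of the $\mathcal Z(x_j+a_j)$ with the divisors attached to a basis of $M$. When $v$ ramifies we use the Krämer model, and Krämer divisors for the basis of $M$.

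**Lemma 4.3.1.** *Let $\Phi_v$ be a function on $(\Lambda_v^\vee/\Lambda_v)^N$. Its Siegel–Weil section extends to a holomorphic section $\Phi_{v,s}$ such that, for all $x$ as above,*
$$\operatorname{vol}(K_v)\log q_w\sum_a\Phi_v(a)\,\mathrm{Int}(x,a)=\gamma_v^{-1}\,W_T'(0,\Phi_{v,s}).$$
*If $v$ is inert and $\Lambda_v$ is unimodular, this section is spherical.*

*Proof.* Let $\mathbf H$ be the unimodular hyperbolic plane. For integers $s\geq0$, put $O_s(T,\Psi)=O(T,\Psi\otimes1_{\mathbf H^s})$. This is a Laurent polynomial in $q_v^{-s}$, and equals $\gamma_v^{-1}W_T(s,\Psi_s)$ for a holomorphic section $\Psi_s$ [Ku, Appendix]. Write $\partial$ for the derivative at $s=0$.

Let $T^\sharp$ be the Gram matrix of $(u,x+a)$, and let $T_1^\sharp$ be that of a basis of $\Lambda_v^\sharp$. For $v$ inert, the main theorem of [LZ] states that
$$\mathrm{Int}(\Lambda_{U,v};x+a)\log q_w=\partial O_s(T^\sharp,1_{\Lambda^\sharp})\big/O(T_1^\sharp,1_{\Lambda^\sharp}).$$

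For $v$ ramified, the main theorem of [HLSY] gives the same formula up to the orbital integral of a Schwartz function on the nearby space. Our conventions differ from theirs in two ways, and each changes the formula by another such term. First, the exceptional divisors contribute a multiple of the number of unimodular lattices containing $(u,x+a)$. Second, they use a different hyperbolic plane. This changes the derivative of the section by an element of the principal series at $s=0$, which is spanned by the Siegel–Weil sections of the two Hermitian spaces [KS].

Möbius inversion restricts the density to those $u$ which are primitive in $\Lambda^\sharp_v\oplus\mathbf H^s$. It also introduces powers of $q_v^{s}$, which do not affect $\partial$ because all the values at $s=0$ vanish. By Witt's theorem, the primitive $u$ form a single orbit. So the primitive density equals
$$c(s)\,O_s(T,1_{a+\Lambda}),$$
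with $c(s)$ independent of $x$ and $a$. The same factorisation, applied to a basis of $\Lambda_v^\sharp$ extending $u$, gives $O(T_1^\sharp,1_{\Lambda^\sharp})=c(0)\operatorname{vol}(K_v)$. This proves the inert case.

In the ramified case, the additional orbital integrals, with $M$ and $a$ fixed, have the form $O(T,\Psi')$ for a Schwartz function $\Psi'$ on $V(v)_v^N$. We absorb them by adding to $\Phi_{v,s}$ a suitable multiple of $s\,\Psi'_s$. ∎

### 4.4. The global identity

Let $f,f'$ be as in Theorem A, and put $\Phi=f\otimes\bar f'\in\mathcal S(\mathbb V_f^N)$.

At $w_j$, one of the two components of a point in the support of $\Phi$ is a difference of matrices from the supports of $f$ and $f'$. The rational centre $\mathrm U(1)(F^+)$ of $G$ leaves $\hat z(f)$ and $Z(f,f')$ unchanged. So we may translate $f$ by a central element which is a unit away from $v_1,v_2$ and which dilates its support at these places as much as we like. We may therefore assume:

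$(*)$ at both $w_1$ and $w_2$, all these differences are invertible.

Write $f,f'$ as sums of pure tensors of small support. By $(*)$, any $x_1,\dots,x_N$ in the support of $\Phi_1\otimes\dots\otimes\Phi_N$ are linearly independent over $F$, and each $\Phi_i$ is as in §4.1.

Let $E(s)$ be the Siegel Eisenstein series formed with the following sections:

- the standard section of the Gaussian at infinity;
- the sections of Lemma 4.3.1 at the non-split places;
- any holomorphic extensions at the split places, spherical almost everywhere.

Since $\mathbb V$ is incoherent, $E(0)=0$. The derivative $E'$ at $s=0$ depends only on the values at $s=0$ of the sections at split places.

**Proposition 4.4.1.** *There is a constant $C_0\ne0$ such that*
$$\mathrm{ht}(f,f')=C_0\sum_{\det T\neq0}E_T'(1)+R(f,f').$$
*The same holds with $\mathsf tf$ in place of $f$, for $\mathsf t\in\mathbb T^S$, with the same sections at non-split places. The form $\mathsf t\mapsto R(\mathsf tf,f')$ is a finite sum of multiples of automorphic characters other than $\lambda_\sigma$.*

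*Proof.* We compute the sum
$$\operatorname{vol}(K)\sum_{t_1,\dots,t_N}\hat Z_{t_1}(\Phi_1)\cdots\hat Z_{t_N}(\Phi_N)\prod_iq_i^{t_i}.\tag{4.4.2}$$
The computation will show that it converges absolutely. Proposition 4.2.1 and (2.3.1) then show that it equals $c^{-1}\mathrm{ht}(f,f')$, since the factors $\vartheta$ cancel.

By $(*)$, the divisors meet properly on the generic fibre and have no common point there. So each term is a sum of local contributions.

*Archimedean places.* By [Liu1] (see also [LZ, §15]), the star product at $\tau$ contributes a constant times $\sum E_T'(1)$. The sum is over those $T$ of signature $(N-1,1)$ at $\tau$ which are positive definite at the other real places.

*Split places.* At least one of $w_1,w_2$ is prime to $p$. So a common point of the divisors has a full set of linearly independent special homomorphisms, and is supersingular. There is no such point, and the contribution is zero.

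*Non-split places.* Let $[\mathcal Z]^{\rm prim}$ be the Möbius sum of the derived classes of the Kudla–Rapoport cycles attached to the lattices $M\supset\Lambda_U$. It is a class of dimension $N$ on $\mathcal Z$, with generic fibre $X_K$. Hence it equals $[\bar X_K]+\mathcal V$, with $\mathcal V$ vertical. By Lemma 3.3.1(2), $\mathcal V$ is supported on the supersingular locus. If $p\notin S$, then $\Lambda_{U,v}$ is unimodular, $\mathcal Z$ is smooth, and $\mathcal V=0$.

By uniformisation, intersecting with $[\mathcal Z]^{\rm prim}$ contributes
$$\operatorname{vol}(K_v)\log q_w\sum_T O(T,\Phi^{v})\prod_iq_i^{T_{ii}}\sum_a\Phi_v(a)\,\mathrm{Int}(x,a).$$
Here $T$ runs over the Gram matrices of bases $x$ of $V(v)$. By Lemma 4.3.1, this is a constant times the sum of $E_T'(1)$ over those $T$ which are represented by $\mathbb V$ everywhere except at $v$. The constant is independent of $v$ and of the level. It is the constant which appears at unramified places in [LZ], where it is shown to agree with the archimedean one.

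All other non-singular $E'_T$ vanish, since two of their local factors do.

It remains to subtract the intersection with $\mathcal V$. By Lemma 4.1.1, its sum over $(t_1,\dots,t_N)$ is $\mathcal L_1\cdots\mathcal L_N\cdot\mathcal V$. This is a multiple of $\int_{\mathcal V}\alpha(f)\,\overline{\alpha(f')}$. By (3.4.2), it is a linear function of finitely many theta functions $\theta_{V(v)}(f'_k\otimes f^p)$. The choices at primes in $S$ do not depend on $\mathsf t$, so Lemma 2.1.1 completes the proof. ∎

## 5. The Eisenstein series

### 5.1. Fourier coefficients

**Lemma 5.1.1.** *Let $P'$ be a rational Siegel parabolic. Consider a holomorphic section which is a translate of the Gaussian section at infinity, and is supported on the open $P'$-orbit at $v_1$ and $v_2$. Suppose that $T$ is singular, or is indefinite at every real place. Then the $T$-th Fourier coefficient of its Eisenstein series along $P'$, at the identity, vanishes to order at least two at $s=0$.*

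*Proof.* By the support condition, the coefficient is a product of local integrals. The archimedean integrals are holomorphic at $s=0$, and vanish there if $T$ has a negative eigenvalue [Sh, §18]. For non-singular $T$, the product over the finite places is holomorphic at $s=0$. Since $d\geq2$, this settles the non-singular case.

Suppose that $T$ has rank $r<N$. Outside a finite set $\Sigma\ni v_1,v_2$ of finite places, the product is
$$b^\Sigma(s)^{-1}\prod_{j=0}^{N-r-1}L^\Sigma(2s-j,\eta^{j+1})$$
by [Sh, §19]. Its order at $s=0$ is at least the number of split places in $\Sigma$.

At $v\in\Sigma$, the local integral is an intertwining operator for $\mathrm U(N-r,N-r)$ followed by an entire Whittaker integral. So its quotient by $L_v(2s,\eta)$ is holomorphic at $s=0$ [KS]. It therefore has at most a simple pole there, and only if $v$ splits. At $v_1$ and $v_2$ the integrand has compact support, so there is no pole. ∎

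### 5.2. Cuspidality

Embed $H$ in $\mathrm U(W\oplus W^-)$ as the first factor. The restriction to $H$ of the Siegel–Weil section of $\Phi$ is $h\mapsto(hf,f')$.

At $v_1$ and $v_2$ this function has compact support. So the section is supported on Lagrangians which are graphs of elements of $H$, and we extend it in $s$ with the same support. By $(*)$, these graphs are transverse to the diagonal. Lemma 5.1.1 then gives
$$\sum_{\det T\ne0}E'_T(1)=E'(1).\tag{5.2.1}$$

**Proposition 5.2.2.** *The restriction of $E'$ to $H(\mathbb A)$ is cuspidal.*

*Proof.* Every proper parabolic subgroup of $H$ contains in its unipotent radical the group $N_\ell$ of transvections along some isotropic line $\ell\subset W$. It suffices to show that the constant term along $N_\ell$ vanishes at each $h\in H(\mathbb A)$.

The translate of the section by $h$ is still supported on graphs at $v_1$ and $v_2$. A graph meets $\ell\oplus0$ trivially. So by weak approximation, any given pair of graphs at $v_1,v_2$ is transverse to a rational Lagrangian containing $\ell\oplus0$. Using a partition of unity, we may assume that one such Lagrangian works for the whole support. Let $P'$ be its stabiliser.

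The group $N_\ell$ lies in the unipotent radical of $P'$. The constant term is therefore a sum of Fourier coefficients along $P'$, indexed by Hermitian forms having an isotropic vector. Such a form is singular or totally indefinite, so Lemma 5.1.1 applies. ∎

## 6. Proofs of the main results

### 6.1. The height formula

*Proof of Theorem A.* At a split place outside $S$, the spherical Hecke algebras of $G$ and $H$ act in the same way on the spherical vector of $\omega$. So replacing $f$ by $\mathsf tf$ applies the corresponding Hecke operator to $E'|_H$.

By Proposition 5.2.2, $E'|_H$ is cuspidal. It has uniform moderate growth, so it decreases rapidly together with all its derivatives. Its expansion in Hecke eigenforms $\phi$ therefore converges absolutely at $1$. By Proposition 4.4.1 and (5.2.1),
$$\mathrm{ht}(\mathsf tf,f')=C_0\sum_\phi\lambda_\phi(\mathsf t)\,(E',\phi)\,\phi(1)+R(\mathsf tf,f').$$
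This form is discrete, and $R$ does not contribute to its $\sigma$-coefficient.

By (A1), the $\phi$ with $\lambda_\phi=\lambda_\sigma$ are those in the packet of $\sigma$. For these, the doubling method [Ya] gives
$$(E(s),\phi)=\frac{L^S(s+1/2,\sigma)}{b^S(s)}\int_{H_{S\cup\infty}}\Phi_s(h)\,\overline{\phi(h)}\,dh .$$
The integral converges near $s=0$ by (A2), and $L^S(1/2,\sigma)=0$. Differentiating at $s=0$ proves the theorem, with $C=C_0/b(0)$. ∎

### 6.2. Vertical cycles

Call $f$ *flat* at $w$ if $\hat z(f)$ has zero intersection with every vertical cycle above $w$. We mean cycles on $\mathcal Y\times\mathcal B$, where $\mathcal Y$ is any regular alteration of a model of $X$, and $\mathcal B$ is the abelian scheme extending $B$.

For flatness, it suffices that $\alpha(f)$ vanishes on every smooth projective variety $D'$ mapping to the special fibre of $\mathcal Y$.

**Lemma 6.2.1.**

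1. *If $w$ lies outside $S$ and $z(f)$ is homologically trivial, then $f$ is flat at $w$.*
2. *If $w$ is split and $f\in\omega[w]$, then $f$ is flat at $w$.*
3. *Let $w$ be non-split and above $S$, let $f\in\omega[w]$, and let $S'\supset S$ be finite. There is $\mathsf t_0\in\mathbb T^{S'}$ with $\lambda_\sigma(\mathsf t_0)=1$ such that every vector in $\mathbb T^S\mathsf t_0f$ is flat at $w$.*

*Proof.* In case (1), all the maps extend to the smooth model of $X$. So $\alpha(f)$ vanishes on its special fibre, by smooth and proper base change.

In cases (2) and (3), the generic point of $D'$ is the reduction of a point $\zeta$ as in §3.3. The class $\alpha(f)|_{D'}$ is a linear function of $(\bigotimes r_{i,\zeta})(f)$. If $\zeta$ does not have supersingular reduction, it vanishes by Proposition 3.3.2. This proves (2).

Otherwise, after an alteration, $\alpha(f)|_{D'}$ is a pullback of one of the classes (3.4.2). The theta functions there lie in a finite-dimensional semisimple Hecke module, and have no $\lambda_\sigma$-component. By (A1), some $\mathsf t_0$ as in (3) kills all of them. ∎

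### 6.3. Non-vanishing in the Chow group

*Proof of Theorem B.*

**Step 1: test vectors.** We claim that each $\omega_v[w]$ maps onto $\sigma_v\otimes\pi_v$. It is stable under $G_v\times H_v$, so it suffices to show that its image is non-zero.

If $v$ splits, the integral in (A2) is non-zero on the characteristic function of a small open subgroup of $\mathrm{GL}_N(F_w)$. If $v$ is non-split, then $\omega_v/\omega_v[w]$ embeds in a representation of $G_v$ induced from the stabiliser of an isotropic line, on which $\mathrm{GL}_1$ acts by $\mu_v|\cdot|^{1/2}$. By hypothesis, $\pi_v$ is not a subquotient of it. This proves the claim.

Choose $\phi\in\sigma$, of Gaussian type at infinity, with $\phi(1)\ne0$. Choose $0\neq e\in\pi_f$, and take $S$ large. By the claim, there are $f,f'$, both mapping to $\phi\otimes e$, such that:

- $f,f'\in\omega[w_j]\cap\omega[\bar w_j]$ for $j=1,2$, where the $w_j$ are split places at which $\pi$ and $\mu$ are unramified;
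- $f\in\omega[w]$ and $f'\in\omega[\bar w]$, for each other split pair $\{w,\bar w\}$ above $S$;
- $f'\in\omega[w]$ for each non-split $w$ above $S$.

The first condition is possible by the argument used at non-split places, because the Satake parameters at $w_j$ are unitary.

Only finitely many other members $\sigma'$ of the packet contribute to $Z(f,f')$, and their theta lifts are not isomorphic to $\pi$. Apply to $f$ an element of the Hecke algebra of $G_S$ which fixes $e$ and kills the components of $f$ in these lifts. This preserves the conditions above. By (A2) and Schur orthogonality at infinity, $Z(f,f')$ is now a non-zero multiple of $|\phi(1)|^2(e,e)$. So the $\sigma$-coefficient in Theorem A is non-zero.

**Step 2: one of the two cycles survives.** Suppose that $z(f)$ and $z(f')$ each vanish in the localisation for arbitrarily large sets of primes. Then there are $\mathsf t_1,\mathsf t_2\in\mathbb T^S$, supported at disjoint sets of primes, with
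$$\lambda_\sigma(\mathsf t_1)=\lambda_\sigma(\mathsf t_2)=1,\qquad z(\mathsf t_1f)=z(\mathsf t_2f')=0.$$

On a regular alteration, $\hat z(\mathsf t_1f)$ is the sum of a smooth archimedean form $\beta$ and of vertical cycles $\mathcal V_w$. Choose a finite set $S'\supset S$ containing the primes below these $w$, and the supports of $\mathsf t_1$ and $\mathsf t_2$. Choose $\mathsf t_0\in\mathbb T^{S'}$ as in Lemma 6.2.1(3), for $f'$ and all non-split places above $S$. For $\mathsf t\in\mathbb T^{S'}$, put $f''=\mathsf t\,\mathsf t_0\mathsf t_2f'$. The class $\hat z(f'')$ also has trivial generic fibre.

By Lemma 6.2.1, at every $w$ above $S'$ at least one of $\mathsf t_1f$ and $f''$ is flat. The contribution of $\mathcal V_w$ to $\mathrm{ht}(\mathsf t_1f,f'')$ is the intersection of the vertical parts of the two classes at $w$, so it vanishes. Hence $\mathrm{ht}(\mathsf t_1f,f'')$ is the pairing of the fixed form $\beta$ with the curvature of $\hat z(f'')$.

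By the proof of Proposition 2.4.1, this curvature at $\tau$ is the product of the theta form $\bigwedge_i\theta_i^\tau$, evaluated on $f''$, with a fixed form on $B$. By Lemma 2.1.1, its spectral expansion has no $\lambda_\sigma$-component. So the $\sigma$-coefficient of the height, as a form on $\mathbb T^{S'}$, is zero. By (A1), restricting from $\mathbb T^S$ to $\mathbb T^{S'}$ does not change this coefficient. This contradicts Step 1.

**Step 3: homological triviality.** By Lemma 2.1.1, the cohomology class of the surviving cycle has no $\lambda_\sigma$-component. So it is killed by a Hecke operator on which $\lambda_\sigma$ is $1$. Applying such an operator to $f$ and $f'$ preserves the conclusions of Step 1. Step 2 then applies again, after enlarging $S$ and choosing the vectors at the new primes as in Step 1 from the outset. Thus the surviving cycle may be taken homologically trivial.

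Explicitly, this last choice requires no Hecke operator at all. A class in $H^N(X)$ lies above the middle degree. It is therefore the Lefschetz image of a class of degree $N-2$, and the automorphic representations which carry it are non-tempered at $\tau$. Such a representation does not have a generic parameter, since cohomological generic parameters are tempered [Ca]. We may thus choose, in Step 1, the Hecke operator of $G_S$ which is applied to $f$ so that it also kills the finitely many constituents of $H^N(X)$ in which $\alpha(f)$ has a component, except those whose component at $S$ is $\pi_S$. There are no exceptions, because $\pi_{v_1}$ is generic and representations with non-generic parameter are non-generic at split places. Doing the same for $f'$ makes both cycles homologically trivial before Step 2. ∎

### 6.4. The twists of a fixed representation

*Proof of Corollary C.* Since $|m_\tau|\le N$ and $m_\tau\equiv N\pmod2$, we can write $\chi^{-1}=\prod\mu_i$, with each $\mu_i$ conjugate-symplectic and with exponents $\pm1$ at infinity. These exponents prescribe the signs of the lines $W_i$.

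Fix a ramified place $u$, chosen as in (2) when that condition applies. Choose the $W_i$ with the prescribed signs, pairwise isomorphic at the inert places, and such that $H$ is quasi-split at all finite places other than $u$. This is possible because the product formula can be satisfied at $u$. Then $H_u$ is also quasi-split, unless $N$ is even and $\sum m_\tau/2$ is odd.

So all the local packets of $H$ attached to $\Pi\otimes\chi\xi$ are non-empty. The archimedean packets contain the discrete series generated by the Gaussian, by comparison of infinitesimal characters. By (A1), there is an automorphic $\sigma$ with these components. It is cuspidal because it is tempered.

If $\mu_v|\cdot|^{\pm1/2}$ occurred in the supercuspidal support of $\pi_v$, then the tempered parameter of $\Pi_v$ would contain some $\mu_v\boxtimes\mathrm{Sym}^{2k-1}$. Condition (1) excludes this at non-split $v$. So Theorem B applies. ∎
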